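\documentclass{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\MCG}{\mathcal{MCG}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\wk}{\prec^{*}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Teichm\"uller space is a K\"ahler--Hadamard manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $S$ be an oriented surface of finite type. We prove that its Teichm\"uller space $\TT(S)$ carries a mapping class group invariant K\"ahler metric which is bi-Lipschitz to the Teichm\"uller metric and has bounded, negative sectional curvature. The curvature is very strongly negative in the sense of Siu, so the curvature operator is nonpositive. When $S$ is closed, McMullen's metric has these properties once its parameters are small enough. As an application, we obtain Lipschitz barycenters for the Teichm\"uller metric and Lipschitz retractions onto the fixed sets of finite groups.
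\end{abstract}

\section{Introduction}

Let $S$ be an oriented surface of finite type whose Teichm\"uller space $\TT(S)$ has positive dimension. We write $\MCG(S)$ for the mapping class group and $d_T$ for the Teichm\"uller metric.

A finite group of isometries of a Hadamard manifold fixes the barycenter of each of its orbits. This argument would solve the Nielsen Realization Problem if $d_T$ were nonpositively curved. Masur \cite{Mas75} showed that it is not, and Minsky \cite{Min96} showed that the thin parts of $\TT(S)$ look like products with a sup metric. The solutions of Kerckhoff \cite{Ker83} and Wolpert \cite{Wol87} therefore use other geometries.

Durham \cite{Dur14} examined which consequences of nonpositive curvature nevertheless hold for $d_T$. For a finite subgroup $H\leq\MCG(S)$ with fixed set $\Fix(H)$, put
\[\Fix^T_R(H)=\{X\in\TT(S)\mid \diam_T(H\cdot X)\leq R\}.\]
He proved that this set lies near $\Fix(H)$ and that orbits of finite order elements have coarse barycenters, but that $\Fix_R^T(H)$ can fail to be quasiconvex. Later work produced coarse barycenters for all finite sets \cite{DMS23,HHP23} and an asymptotically $\mathrm{CAT}(0)$ metric equivariantly quasiisometric to $d_T$ \cite{DMS25}. These results raise the question of whether $d_T$ is a bounded distortion of a metric which really is nonpositively curved.

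The same question has a complex analytic side. The Weil--Petersson metric is K\"ahler and negatively curved \cite{Tro86,Wol86}, with nonpositive curvature operator \cite{Sch86,Wu14,LSYY17}, but it is incomplete. McMullen \cite{McM00} perturbed it to a complete K\"ahler metric which is comparable to $d_T$ and has bounded curvature. Liu--Sun--Yau \cite{LSY} found another such metric whose Ricci and holomorphic sectional curvatures are negative. Neither work controls the sign of the sectional curvature. Indeed, Farb conjectured that for genus at least two, moduli space has no complete Riemannian metric of finite volume and bounded nonpositive curvature \cite[Conjecture 4.4]{Far06}.

We show that all of these properties can be had at once, without changing the complex structure.

\begin{theorem}[Negatively curved K\"ahler metric]\label{t:1}
There is a smooth $\MCG(S)$-invariant K\"ahler metric $h$ on $\TT(S)$ with the following properties.
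\begin{enumerate}
\item The norm of $h$ is uniformly comparable to the Teichm\"uller norm. In particular, $h$ is complete and gives moduli space finite volume.
\item The sectional curvature of $h$ is bounded and everywhere negative.
\item The curvature of $h$ is very strongly negative in the sense of Siu. In particular, its Riemannian curvature operator is nonpositive.
\end{enumerate}
\end{theorem}

Thus Farb's conjecture fails even among K\"ahler metrics comparable to $d_T$. The curvature cannot be bounded away from zero when $\dim_{\mathbb C}\TT(S)\geq2$, by a theorem of Brock--Farb \cite{BF06}.

For closed surfaces the metric is a familiar one. Given $\ell_0>0$, fix a smooth function $\varphi$ on $(0,\infty)$ which equals $\log(\ell/\ell_0)$ for $\ell\leq\ell_0/2$ and vanishes for $\ell\geq\ell_0$. Let $g$ be the Weil--Petersson Hermitian metric. \emph{McMullen's metric} is
\begin{equation}\label{e:mcm}
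h=g+\eps\,\partial\bar\partial F,\qquad F=\sum_\alpha\varphi(\ell_\alpha),
\end{equation}
where $\ell_\alpha$ is the hyperbolic length of $\alpha$ and the locally finite sum runs over simple closed curves.

\begin{theorem}[McMullen's metric is negatively curved]\label{t:2}
Let $S$ be closed of genus at least two. If $\ell_0$ is small in terms of $S$, and $\eps>0$ is small in terms of $S$ and $\varphi$, then the metric \eqref{e:mcm} satisfies the conclusions of Theorem \ref{t:1}.
\end{theorem}

The barycenter argument can now be run, and it gives statements about $d_T$ with no additive errors.

\begin{theorem}[Barycenters and almost fixed points]\label{t:3}
There is $C=C(S)$ such that the following hold.
\begin{enumerate}
\item There is an equivariant map from the probability measures on $(\TT(S),d_T)$ with finite first moment to $(\TT(S),d_T)$ which sends the Dirac mass at $X$ to $X$ and is $C$-Lipschitz for the $1$-Wasserstein distance.
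\item For each finite $H\leq\MCG(S)$ there is a $C$-Lipschitz retraction $\pi_H:\TT(S)\to\Fix(H)$ with $d_T(X,\pi_HX)\leq C\,\diam_T(H\cdot X)$.
\item For each $R>0$ there is an $H$-invariant, $h$-convex set containing $\Fix^T_{R}(H)$ and contained in $\Fix^T_{CR}(H)$.
\end{enumerate}
\end{theorem}

We now sketch the proof of Theorem \ref{t:2}. The difficulty is that the perturbation is not small in the thin part, while the Weil--Petersson curvature of a plane there can be as small as a product of powers of several short lengths. An error which is small in terms of one short curve may be enormous in terms of another.

To deal with this, we fix a bounded pants decomposition $\PP$ and measure every quantity against the matrix $w_{\alpha\beta}=g(\nabla\ell_\alpha,\nabla\ell_\beta)$, where $\alpha,\beta\in\PP$. This matrix is a Green's function, so the maximum principle determines its entries up to bounded factors. It bounds the negativity of the Weil--Petersson curvature from below. It also bounds the complex Hessians of the functions $1/\ell_\alpha$ from above, and by interpolation it bounds their derivatives, with an arbitrarily small loss in the exponent. Expanding the curvature of $h$ then gives three kinds of terms. The terms involving a single short curve make the curvature more negative, by enough to pay for the loss in the exponent. One term, which couples two short curves, is as large as the Weil--Petersson curvature itself, and we beat it by comparing explicit constants. All the other terms are negligible.

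The frame of length gradients and the collar estimates come from Wolpert's work \cite{Wol08,Wol12}, and Lemma \ref{l:gram} is a form of Riera's formula \cite{Rie05}. The use of quasifuchsian groups to bound derivatives is due to McMullen \cite{McM00}; see also \cite{BMW12}. The terms involving one short curve are those of the Calabi ansatz on a punctured disk bundle.

\section{Preliminaries}

\subsection{Conventions and notation}

Until Section \ref{s:app}, the surface $S$ is closed of genus at least two, and $\xi=\dim_{\mathbb C}\TT(S)$. We write $A\prec B$ or $A=O(B)$ if $|A|\leq CB$, and $A\asymp B$ if $A\prec B\prec A$. Through Subsection \ref{ss:hess}, the constant $C$ depends only on $S$. After that it may also depend on $\ell_0$ and $\varphi$. It never depends on $\eps$ or on the point of $\TT(S)$.

\subsection{Curvature of K\"ahler metrics}

For a K\"ahler metric $h$ in holomorphic coordinates, set
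\begin{equation}\label{e:theta}
\Theta^h_{i\bar jk\bar l}=\partial_k\bar\partial_lh_{i\bar j}-\sum_{p,q}h^{p\bar q}\,\partial_kh_{i\bar q}\,\bar\partial_lh_{p\bar j}.
\end{equation}
We evaluate any tensor $\Theta$ with these indices on $A=\sum A^{i\bar j}\partial_i\otimes\bar\partial_j$ by
\[\Theta(A)=\sum\Theta_{i\bar jk\bar l}\,A^{i\bar j}\,\overline{A^{l\bar k}}.\]
The curvature of $h$ is \emph{very strongly negative} \cite{Siu80} if $\Theta^h(A)>0$ for all $A\neq0$. The curvature operator of $\re h$ vanishes on bivectors of types $(2,0)$ and $(0,2)$, and on those of type $(1,1)$ it is a negative multiple of $\Theta^h$. In particular
\[\langle R(u,v)v,u\rangle=-\tfrac12\Theta^h(u\otimes\bar v-v\otimes\bar u).\]
So very strong negativity implies that the curvature operator is nonpositive and that the sectional curvature is negative.

For Hermitian forms $\sigma,\tau$ we put
\[\sigma(A)=\sum\sigma_{i\bar j}A^{i\bar j},\qquad \|A\|^2_{\sigma,\tau}=\sum\sigma_{i\bar l}\tau_{k\bar j}A^{i\bar j}\overline{A^{l\bar k}},\qquad(\sigma\odot\tau)_{i\bar jk\bar l}=\sigma_{i\bar j}\tau_{k\bar l}+\sigma_{i\bar l}\tau_{k\bar j}.\]
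Then $(\sigma\odot\tau)(A)=\sigma(A)\overline{\tau(A)}+\|A\|^2_{\sigma,\tau}$. On semipositive forms, $\|A\|^2_{\sigma,\tau}$ is nonnegative and increasing in both $\sigma$ and $\tau$.

\subsection{The Weil--Petersson metric and length functions}

Tangent vectors at $X\in\TT(S)$ are harmonic Beltrami differentials, and $g(u,v)=\int_Xu\bar v\,dA$. The harmonic representative of a bounded Beltrami differential $\nu$ is given on $\mathbb H^2$ by an integral kernel of modulus $O(e^{-2d(z,z')})$ \cite{Ahl61}.

Let $L=1-\Delta/2$ and $D=L^{-1}$. The operator $D$ is positive and satisfies $D1=1$. Its kernel $G(z,z')>0$ is the sum over the deck group of a kernel on $\mathbb H^2$ which is $\succ e^{-2d}$ everywhere and $\asymp e^{-2d}$ when $d$ is bounded below. We often use the \emph{maximum principle}: a continuous function cannot have a negative local minimum in an open set on which $Lf\geq0$.

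Given $A=\sum A^{i\bar j}u_i\otimes\bar u_j$, write $A(z,z')=\sum A^{i\bar j}u_i(z)\overline{u_j(z')}$.

\begin{theorem}[Tromba, Wolpert \cite{Tro86,Wol86}]\label{t:tw}
For harmonic Beltrami differentials $u_i$,
\[\Theta^g_{i\bar jk\bar l}=\int_XD(u_i\bar u_j)u_k\bar u_l\,dA+\int_XD(u_i\bar u_l)u_k\bar u_j\,dA.\]
Since $D$ is positive, it follows that
\[\Theta^g(A)\geq\GG(A):=\iint G(z,z')\,|A(z,z')|^2\,dA\,dA'.\]
\end{theorem}

Let $\alpha$ be a simple closed geodesic of length $\ell=\ell_\alpha$. Its annular cover is
\[X_\alpha=\{s+i\theta\mid s\in\mathbb R/\ell\mathbb Z,\ 0<\theta<\pi\},\qquad\text{with metric }(ds^2+d\theta^2)/\sin^2\theta.\]
Here $\alpha=\{\theta=\pi/2\}$, and $1/\sin\theta$ is the hyperbolic cosine of the distance to $\alpha$. In this coordinate a harmonic Beltrami differential is $u=\bar f\sin^2\theta$ with $f$ holomorphic. Let $c_\alpha(u)$ be the mean of $u$ on $\alpha$. Then
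\[u=c_\alpha(u)\sin^2\theta+u^\circ,\]
where $u^\circ$ has mean zero on every circle $\theta=\mathrm{const}$. For functions on $\alpha$, let $T(f_1,f_2)=\int_\alpha f_1(1-\partial_s^2)^{-1}f_2\,ds$.

\begin{theorem}[Gardiner \cite{Gar75}; Wolf, Theorem 1.1 in \cite{Wlf12}]\label{t:wolf}
For the metric $\re g$, the gradient $\nabla\ell_\alpha$ is the sum over the lifts of $\alpha$ to $\mathbb H^2$ of the Beltrami differentials $\frac2\pi\sin^2\theta$. Moreover,
\[d\ell_\alpha(u)=\int_\alpha\re u\,ds,\qquad \Hess\ell_\alpha(u,u)=\int_\alpha D(|u|^2)\,ds+T(\im u,\im u).\]
\end{theorem}

In particular $g(u,\nabla\ell_\alpha)=\ell_\alpha c_\alpha(u)$ and $\partial\ell_\alpha=\frac12\ell_\alpha c_\alpha$.

\subsection{Bounded pants decompositions}

Choose $B=B(S)$ so that every $X\in\TT(S)$ has a pants decomposition whose curves have length at most $B/3$ \cite{Bus92}. From now on, $\PP$ denotes a pants decomposition of $X$ with lengths at most $B$.

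By the collar lemma, there is $\ell_*=\ell_*(S)\leq1/10$ such that every closed geodesic of length at most $\ell_*$ belongs to $\PP$. For such a curve let $C_\alpha=\{\ell_\alpha\leq\theta\leq\pi-\ell_\alpha\}$, and for the other curves of $\PP$ let $C_\alpha=\emptyset$. These collars are embedded and pairwise disjoint. Define
\[\varrho=\ell_\alpha/\sin\theta\ \text{ on }C_\alpha,\qquad\varrho=1\ \text{ outside the collars}.\]
We also fix a radius, depending only on $S$, for which the neighborhoods $K_\alpha$ of the curves $\alpha\in\PP$ are embedded annuli a definite distance apart.

\begin{theorem}[Wolpert; Section 4 of \cite{Wol08} and Section 3 of \cite{Wol12}]\label{t:frame}
The covectors $c_\alpha$, $\alpha\in\PP$, form a complex basis of the cotangent space, and $g(u,u)\asymp\sum_{\alpha\in\PP}\ell_\alpha|c_\alpha(u)|^2$.
\end{theorem}

Let $u_\alpha$, $\alpha\in\PP$, be the dual basis. All tensor components below are taken in this basis, so the indices $i,j,k,l,p,q$ also range over $\PP$.

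\subsection{Uniform bounds on derivatives}

Let $\mu_1,\dots,\mu_\xi$ be Beltrami differentials on $X$ with $|\mu_i|\prec1$. Choose $r\succ1$ so that $|\sum z^i\mu_i|\leq1/2$ for $|z|\leq r$, and let $X_z$ be the deformation of $X$ by $\sum z^i\mu_i$.

\begin{lemma}[McMullen]\label{l:analytic}
On $|z|\leq r/2$, the functions $g_{i\bar j}(z)$ and $\log(\ell_\alpha(X_z)/\ell_\alpha(X))$ have derivatives of each order bounded in terms of $S$ and the order.
\end{lemma}

\begin{proof}
The quasifuchsian group uniformizing $X_z$ and $\overline{X_{z'}}$ depends holomorphically on $(z,\bar z')$. The complex length of $\alpha$ in this group has positive real part. So its logarithm has bounded imaginary part, and hence bounded derivatives.

Let $\Sigma(z,\bar z')$ be the projective structure which this group induces on $X_z$. The difference $\Sigma(z,\bar z')-\Sigma(z,0)$ is a cotangent vector at $X_z$. It is holomorphic in $(z,\bar z')$ and is bounded by Nehari's theorem. On the diagonal $z'=z$ it is a constant multiple of a primitive of the Weil--Petersson form \cite[Section 7]{McM00}. Cauchy's estimates finish the proof.
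\end{proof}

\section{Interactions between pants curves}

In this section we introduce the weights which govern all later estimates, and we prove the two inequalities in which numerical constants matter.

\subsection{The weights}

Let $\delta_\alpha$ be arclength measure on $\alpha\in\PP$, and define
\[P_\alpha=D\delta_\alpha,\qquad w_{\alpha\beta}=\int_\beta P_\alpha\,ds=\int_\alpha\int_\beta G.\]
The rotationally symmetric solutions of $Lf=0$ on $X_\alpha$ are spanned by $\cot\theta$ and $1-\theta\cot\theta$. Put $b(\theta)=\frac2\pi(1-\theta\cot\theta)$ for $\theta\leq\pi/2$, and $b(\pi-\theta)=b(\theta)$. Then $Lb=\delta_\alpha$ and $b\asymp\sin^2\theta$, and $P_\alpha$ is the sum of $b$ over the lifts of $\alpha$. Hence
\begin{equation}\label{e:series}
P_\alpha(z)\asymp\sum_{\tilde\alpha}e^{-2d(z,\tilde\alpha)}.
\end{equation}
In particular $P_\alpha$ changes by a bounded factor over a bounded distance, so $P_\alpha\asymp w_{\alpha\beta}/\ell_\beta$ on $K_\beta$.

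\begin{lemma}[The weights form a Gram matrix]\label{l:gram}
For $\alpha,\beta\in\PP$ we have $g(\nabla\ell_\alpha,\nabla\ell_\beta)=w_{\alpha\beta}$.
\end{lemma}

\begin{proof}
The left side is real because the curves do not cross \cite[Section 3]{Wol12}. Fix a lift of $\beta$. Away from this lift, the form $b|v|^2-\Hess b(v,v)$ is traceless, and by symmetry it is diagonal in the coordinates $(s,\theta)$. On the unit vector in the $s$ direction its value is $b+b'\sin\theta\cos\theta=\frac2\pi\sin^2\theta$. Along any geodesic disjoint from the lift, $b-\ddot b$ is therefore the real part of the Beltrami differential $\frac2\pi\sin^2\theta$, read in the frame of that geodesic. The same holds along the lift itself, where $b=\frac2\pi$. Summing over lifts gives $P_\beta-\ddot P_\beta=\re\nabla\ell_\beta$ along $\alpha$. Now integrate over $\alpha$.
\end{proof}

\begin{lemma}[Shape of $P_\alpha$]\label{l:shape}
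We have $P_\alpha=b\,1_{C_\alpha}+O(\ell_\alpha^2\varrho)$. Consequently $P_\alpha\prec1$, $P_\alpha\asymp1$ on $\alpha$, and
\[0\leq w_{\alpha\alpha}-\tfrac2\pi\ell_\alpha\prec\ell_\alpha^4,\qquad w_{\alpha\beta}\prec\ell_\alpha^2\ell_\beta^2\quad(\alpha\neq\beta).\]
\end{lemma}

\begin{proof}
Let $\chi$ be a rotationally symmetric cutoff with bounded hyperbolic derivatives. If $C_\alpha\neq\emptyset$, take $\chi=0$ where $\sin\theta\leq\ell_\alpha$ and $\chi=1$ where $\sin\theta\geq2\ell_\alpha$. Otherwise take $\chi$ supported in $K_\alpha$ and equal to $1$ near $\alpha$. In both cases $L(\chi b)=\delta_\alpha+O(\ell_\alpha^2)$, so $f=P_\alpha-b1_{C_\alpha}$ is $O(\ell_\alpha^2)$ on $X$.

Inside each collar $C_\gamma$ we have $Lf=0$. Comparing $f$ with the solution $1+(\frac\pi2-\theta)\cot\theta\asymp1/\sin\theta$ gives $f\prec\ell_\alpha^2\ell_\gamma/\sin\theta$ there. The consequences follow by integration, together with the inequality $P_\alpha\geq\frac2\pi$ on $\alpha$.
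\end{proof}

Two distinct curves of $\PP$ are \emph{adjacent} if they lie on the boundary of a common pair of pants. A \emph{chain} is a sequence of distinct curves in which consecutive terms are adjacent.

\begin{lemma}[Chain formula]\label{l:chain}
For $\alpha,\beta,\gamma\in\PP$ the following hold.
\begin{enumerate}
\item $(w_{\alpha\gamma}/\ell_\gamma)P_\gamma\prec P_\alpha$. Hence $w_{\alpha\gamma}w_{\gamma\beta}\prec\ell_\gamma w_{\alpha\beta}$. Also $w_{\alpha\beta}\prec\min(\ell_\alpha,\ell_\beta)$.
\item If $\alpha\neq\beta$, then $w_{\alpha\beta}\asymp\max\ \ell_{\alpha_0}^2\ell_{\alpha_1}^3\cdots\ell_{\alpha_{n-1}}^3\ell_{\alpha_n}^2$, where the maximum is over chains from $\alpha_0=\alpha$ to $\alpha_n=\beta$.
\item $\varrho P_\alpha P_\beta\prec w_{\alpha\beta}$ everywhere on $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The first inequality holds on $\gamma$, and so everywhere by the maximum principle. Integrating it over $\beta$ gives the second. The third holds because $P_\alpha,P_\beta\prec1$.

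(2) Call the maximum $W_{\alpha\beta}$, and put $W_{\alpha\alpha}=\ell_\alpha$. Adjacent curves $\gamma,\gamma'$ are joined by an arc of length $d$ with $e^{-d}\asymp\ell_\gamma\ell_{\gamma'}$. Thus $w_{\gamma\gamma'}\succ\ell_\gamma^2\ell_{\gamma'}^2$ by \eqref{e:series}, and (1) gives $w_{\alpha\beta}\succ W_{\alpha\beta}$.

For the reverse inequality, suppose that $w_{\alpha\gamma}\prec W_{\alpha\gamma}$ is known for all $\gamma$ in a proper subset $\mathcal Q\subset\PP$ containing $\alpha$. Let $\mathcal Q'$ be the set of curves in $\mathcal Q$ which are adjacent to a curve outside $\mathcal Q$. Apply the maximum principle on the components of $X\setminus\bigcup\mathcal Q$ which contain a curve of $\PP$. It gives
\begin{equation}\label{e:cut}
P_\alpha\prec\sum_{\gamma\in\mathcal Q'}\frac{w_{\alpha\gamma}}{\ell_\gamma}P_\gamma
\end{equation}
on these components. By Lemma \ref{l:shape}, every $\beta\notin\mathcal Q$ then satisfies $w_{\alpha\beta}\prec\ell_\beta^2\max_{\gamma\in\mathcal Q'}W_{\alpha\gamma}\ell_\gamma$. Take $\gamma$ attaining this maximum and $\beta\notin\mathcal Q$ adjacent to it. Then $W_{\alpha\gamma}\ell_\gamma\ell_\beta^2\prec W_{\alpha\beta}$, as we see by appending $\beta$ to an optimal chain, or by truncating that chain if it already contains $\beta$. So $\beta$ can be added to $\mathcal Q$. Starting from $\{\alpha\}$, we exhaust $\PP$ in fewer than $\xi$ steps.

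(3) On a pair of pants $Y$, the maximum principle gives \eqref{e:cut} with the sum taken over $\gamma\subset\partial Y$, and likewise for $P_\beta$. By (1), it is enough to treat two curves $\gamma,\gamma'\subset\partial Y$. Lemma \ref{l:shape} gives $\varrho P_\gamma^2\prec\ell_\gamma$. For $\gamma\neq\gamma'$ it gives $\varrho P_\gamma P_{\gamma'}\prec\ell_\gamma^2\ell_{\gamma'}^2\prec w_{\gamma\gamma'}$, because $\varrho^2\sin^2\theta=\ell_\gamma^2$ on $C_\gamma$.
\end{proof}

\begin{lemma}[Inverses]\label{l:inv}
Let $m_\alpha\geq\ell_\alpha$ for $\alpha\in\PP$. Suppose that $M$ is a Hermitian matrix with $M\asymp\mathrm{diag}(m_\alpha)$ as forms and $M_{\alpha\beta}\prec w_{\alpha\beta}$ for $\alpha\neq\beta$. Then $(M^{-1})_{\alpha\alpha}\prec1/m_\alpha$, and $(M^{-1})_{\alpha\beta}\prec w_{\alpha\beta}/(m_\alpha m_\beta)$ for $\alpha\neq\beta$.
\end{lemma}

\begin{proof}
The matrix $\widehat M=(M_{\alpha\beta}/\sqrt{m_\alpha m_\beta})$ has eigenvalues $\asymp1$. By the Cayley--Hamilton theorem, its inverse is a polynomial in $\widehat M$ of degree less than $\xi$ with bounded coefficients. By Lemma \ref{l:chain}(1), the off-diagonal entries of these powers of $\widehat M$ are $O(w_{\alpha\beta}/\sqrt{m_\alpha m_\beta})$.
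\end{proof}

By Theorem \ref{t:frame} and Lemma \ref{l:gram}, this applies to $M=w$ with $m_\alpha=\ell_\alpha$. We obtain
\begin{equation}\label{e:frame}
u_\alpha=\sum_\beta x_{\alpha\beta}\nabla\ell_\beta\ \text{ with }\ x_{\alpha\beta}\prec\frac{w_{\alpha\beta}}{\ell_\beta},\qquad g_{\alpha\bar\beta}\prec w_{\alpha\beta},\qquad g^{\alpha\bar\beta}=\frac{w_{\alpha\beta}}{\ell_\alpha\ell_\beta}.
\end{equation}

\subsection{Two estimates with explicit constants}

Let $\ell_0\leq\ell_*/3$, and let $\EE\subset\PP$ be the set of curves of length less than $\ell_0/2$.

\begin{lemma}[Lower bound for Weil--Petersson negativity]\label{l:lower}
We have $\GG(A)\succ\sum_{\alpha,\beta}w_{\alpha\beta}|A^{\alpha\bar\beta}|^2$. If $\ell_0$ is small in terms of $S$, then also
\[\GG(A)\geq\tfrac32\sum_{e\neq e'\in\EE}w_{ee'}|A^{e\bar e'}|^2.\]
\end{lemma}

\begin{proof}
The mean of $A(z,z')$ over a circle parallel to $\alpha$ and a circle parallel to $\beta$ is $A^{\alpha\bar\beta}\sin^2\theta\sin^2\theta'$. So the mean of $|A(z,z')|^2$ is at least $|A^{\alpha\bar\beta}|^2\sin^4\theta\sin^4\theta'$.

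On $K_\alpha\times K_\beta$ we have $G\succ w_{\alpha\beta}/(\ell_\alpha\ell_\beta)$. For $\alpha\neq\beta$ this holds because $G$ varies by a bounded factor there. For $\alpha=\beta$ the translates under the cyclic group of $\alpha$ already give $G\succ1/\ell_\alpha$. Since $K_\alpha$ has area $\asymp\ell_\alpha$, the first claim follows.

For the second, integrate over the products of the bands $\{\pi/4\leq\theta\leq3\pi/4\}$ around $e$ and $e'$. The circles in these bands have length $O(\ell_0)$. By Harnack's inequality, we may replace $G$ by its mean $\bar G(\theta,\theta')$ over the two circles at the cost of a factor $1-O(\ell_0)$. In each variable, $\bar G$ is a positive solution of $f''=2f/\sin^2\theta$, and so it is convex. Its even part about $\pi/2$ is therefore at least its value at $\pi/2$. Finally, $\bar G(\frac\pi2,\frac\pi2)=w_{ee'}/(\ell_e\ell_{e'})$, and the integral of $\sin^4\theta$ over the band around $e$ is $(\frac\pi4+\frac12)\ell_e$. As $(\frac\pi4+\frac12)^2>\frac32$, we are done.
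\end{proof}

\begin{lemma}[Coupling of two short curves]\label{l:couple}
Let $0<\eps\leq1$ and $h_0=g+\frac\eps4\sum_{e\in\EE}|c_e|^2$. If $\ell_0$ is small in terms of $S$, then
\[\eps^2|h_0^{e\bar e'}|\leq40\,w_{ee'}\qquad\text{for all distinct }e,e'\in\EE.\]
\end{lemma}

\begin{proof}
Let $N$ be the $\EE\times\EE$ block of $g^{-1}$, so that $N_{\beta\gamma}=w_{\beta\gamma}/(\ell_\beta\ell_\gamma)$. The corresponding block of $h_0^{-1}$ is
\[(N^{-1}+\eps/4)^{-1}=\frac4\eps-\frac{16}{\eps^2}(N+4/\eps)^{-1}.\]
Let $(t_\beta)_{\beta\in\EE}$ be the column of $(N+4/\eps)^{-1}$ indexed by $e$. We must show that $16|t_{e'}|\leq40w_{ee'}$. By Lemma \ref{l:shape},
\[0<t_e\leq(N^{-1})_{ee}=\tfrac\pi2\ell_e\,(1+O(\ell_0^3)).\]

Set $f=\sum_\beta t_\beta P_\beta/\ell_\beta$. Its mean on $\beta$ is $\bar f_\beta=(Nt)_\beta$, which equals $-4t_\beta/\eps$ when $\beta\neq e$. We claim that $f\geq0$.

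Suppose instead that $\min f=-m<0$. By the maximum principle, the minimum is attained on a curve $\beta$ with $t_\beta<0$. Then $\beta\neq e$ and $\bar f_\beta>0$. Write $\ell=\ell_\beta$, and let $f_n(\theta)$ be the Fourier coefficients of $f$ in $s$ on the band $\pi/4\leq\theta\leq3\pi/4$ around $\beta$. On this band, $Lf=-(\eps\bar f_\beta/4\ell)\delta_\beta$. So the even part of $f_0$ has value $\bar f_\beta$ and one-sided derivatives $O(\bar f_\beta/\ell)$ at $\pi/2$, whence
\[f_0(\pi/4)+f_0(3\pi/4)\prec\bar f_\beta/\ell.\]
For $n\neq0$, the coefficient $f_n$ solves $f_n''=((2\pi n/\ell)^2+2/\sin^2\theta)f_n$ across the whole band. Also $|f_n|\leq f_0+m$, because $f+m\geq0$. Therefore
\[\sum_{n\neq0}|f_n(\pi/2)|\prec e^{-1/\ell}(m+\bar f_\beta/\ell).\]
For small $\ell_0$, the left side is thus at most $(m+\bar f_\beta)/2$. It follows that $f>-m$ on $\beta$, a contradiction.

The claim gives $t_\beta\leq0$ for all $\beta\neq e$. Hence $0\leq\bar f_{e'}\leq N_{e'e}t_e+N_{e'e'}t_{e'}$. Since $N_{e'e'}\geq2/(\pi\ell_{e'})$, we get $|t_{e'}|\leq\frac{\pi^2}4w_{ee'}(1+O(\ell_0^3))$. This suffices because $4\pi^2<40$.
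\end{proof}

\section{Derivatives of short lengths}

We now show that the derivatives of $1/\ell_e$, up to order four, are controlled by the weights. The second derivatives are computed directly, and the higher ones are obtained by interpolation.

\subsection{Second derivatives}\label{ss:hess}

Let $e\in\PP$ have length $\ell=\ell_e\leq\ell_*$. Write $\nabla^2$ for the $(2,0)$ part of the Weil--Petersson Hessian, and define
\[a=-\partial\log\ell=-\tfrac12c_e,\qquad\sigma=a\otimes\bar a,\qquad\tau=\frac{\partial\bar\partial\ell}{\ell}-2\sigma,\qquad y=-\frac{\nabla^2\ell}{\ell}-a\otimes a.\]
We add a superscript $e$ when several curves are in play. If $U$ is a constant multiple of $1/\ell$, then
\begin{equation}\label{e:U}
\partial U=Ua,\qquad\partial\bar\partial U=-U\tau,\qquad\nabla^2U=U(3\,a\otimes a+y),\qquad\partial\bar\partial\log\ell=\sigma+\tau.
\end{equation}

We say that a harmonic Beltrami differential $u$ has \emph{type} $\alpha$ if $|u|\prec P_\alpha$. In that case $c_\gamma(u)\prec w_{\alpha\gamma}/\ell_\gamma$ for every $\gamma\in\PP$.

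\begin{lemma}\label{l:hess}
The form $\tau$ is semipositive, and $\sigma+\tau\succ\sum_\alpha(w_{\alpha e}/\ell)|c_\alpha|^2$. If $u$ and $v$ have types $\alpha$ and $\beta$, then
\[g(u,v)\prec w_{\alpha\beta},\qquad\tau(u,v)\prec\ell\,w_{\alpha\beta},\qquad y(u,v)\prec w_{\alpha e}w_{\beta e}.\]
\end{lemma}

\begin{proof}
Write $c=c_e$. Splitting the Hessian in Theorem \ref{t:wolf} into types gives
\[\partial\bar\partial\ell(u,v)=\tfrac12\int_XP_eu\bar v\,dA+\tfrac14T(u,\bar v),\qquad\nabla^2\ell(u,v)=-\tfrac14T(u,v).\]
Since $T(u,v)=\ell c(u)c(v)+T(u^\circ,v^\circ)$, this becomes
\begin{equation}\label{e:tau}
2\ell\,\tau(u,v)=\int_XP_eu\bar v\,dA-\frac\ell2c(u)\overline{c(v)}+\frac12T(u^\circ,\bar v^\circ),\qquad 4\ell\,y(u,v)=T(u^\circ,v^\circ).
\end{equation}
A direct integration gives $\int_{X_e}b\sin^4\theta\,dA=\ell/2$. By unfolding, $\int_XP_e|u|^2=\int_{X_e}b|u|^2\geq\frac\ell2|c(u)|^2$, so $\tau\geq0$. It follows that
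\[(\sigma+\tau)(u,u)\geq\frac{\partial\bar\partial\ell(u,u)}{2\ell}\geq\frac1{4\ell}\sum_\alpha\int_{K_\alpha}P_e|u|^2\,dA\succ\sum_\alpha\frac{w_{\alpha e}}{\ell}|c_\alpha(u)|^2.\]

Now let $u,v$ have types $\alpha,\beta$. To bound $g(u,v)$, expand both vectors in the basis $u_\gamma$ and use \eqref{e:frame} and Lemma \ref{l:chain}(1).

Take $z\in C_e$ with coordinate $\theta$. The annulus $|\theta'-\theta|\leq\frac12\sin\theta$ in $X_e$ lies within bounded distance of $z$, so $|u|\prec P_\alpha(z)$ on it. This annulus has modulus $1/\varrho(z)$, and the nonconstant Fourier modes of a holomorphic function decay exponentially toward its middle. Hence
\[|u^\circ|\prec e^{-\pi/\varrho}P_\alpha\prec\varrho^2P_\alpha\qquad\text{on }C_e,\]
and similarly for $v$. On $e$ itself this reads $|u^\circ|\prec\ell w_{\alpha e}$. So both $T$ terms in \eqref{e:tau} are $O(\ell^3w_{\alpha e}w_{\beta e})$. This proves the bound on $y$ and disposes of the last term of $\tau$.

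The remaining part of $2\ell\tau(u,v)$ equals
\[\int_X(P_e-b1_{C_e})u\bar v\,dA+\int_{C_e}b\,u^\circ\bar v^\circ\,dA-c(u)\overline{c(v)}\int_{X_e\setminus C_e}b\sin^4\theta\,dA.\]
The first two integrands are $O(\ell^2\varrho P_\alpha P_\beta)$, by Lemma \ref{l:shape} and the relation $b\asymp\ell^2/\varrho^2$ on $C_e$. By Lemma \ref{l:chain}(3), their integrals are $O(\ell^2w_{\alpha\beta})$. The last integral is $O(\ell^6)$, so the last term is $O(\ell^4w_{\alpha e}w_{\beta e})=O(\ell^5w_{\alpha\beta})$.
\end{proof}

\subsection{Higher derivatives}

Fix $\ell_0\leq\ell_*/3$ small enough for Lemmas \ref{l:lower} and \ref{l:couple}, and fix $\varphi$. For a bounded positive quantity $Q$, we write
\[x\wk Q\quad\text{if for every }\kappa\in(0,1)\text{ we have }|x|\leq C_\kappa Q^{1-\kappa}.\]
Such estimates can be multiplied. They can also be contracted, in the following sense. By Lemma \ref{l:chain}(1), for bounded $n$ the monomial
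\[Q=\frac{w_{\alpha_0\alpha_1}w_{\alpha_1\alpha_2}\cdots w_{\alpha_{n-1}\alpha_n}}{\ell_{\alpha_1}\cdots\ell_{\alpha_{n-1}}}\]
satisfies $Q\prec w_{\alpha_0\alpha_n}$, and also $Q\prec w_{\alpha_{s-1}\alpha_s}$ for each $s$. So if we raise each factor of the numerator to the power $1-\kappa$, the result is $\prec Q^{1-n\kappa}\prec w_{\alpha_0\alpha_n}^{1-n\kappa}$. We call this the \emph{contraction rule}.

Subscripts on a function now denote partial derivatives.

\begin{proposition}[Good coordinates]\label{p:coord}
Suppose that the curves of $\PP$ have length at most $B/3$ on $X$. There are holomorphic coordinates centered at $X$ in which $\partial_\alpha=u_\alpha$ and $\partial_kg_{i\bar j}=0$ at $X$, and such that the following hold at $X$ for each $e\in\PP$ with $\ell_e\leq\ell_0$. Here $U=\ell_e(X)/\ell_e$.
\begin{enumerate}
\item Each of $U_{i\bar j}$, $U_{ik\bar j}$ and $U_{i\bar jk\bar l}$ is $\wk\ell_ew_{ij}$.
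\item Both $\ell_eU_{i\bar j}$ and $\ell_eU_{ik\bar j}$ are $\wk w_{ie}$.
\item If $\ell_e\geq\ell_0/2$ and $f=\varphi(\ell_e)$, then $f_{i\bar j}\prec w_{ij}$, and $f_{ik\bar j}$ and $f_{i\bar jk\bar l}$ are $\wk w_{ij}$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first build a chart in which every coordinate field has a definite type. Let $\nu_\beta$ be the Beltrami differential supported on $K_\beta$ which in the coordinate $s+i\theta$ is the constant $1/\vartheta$, where $\vartheta$ is the length of the range of $\theta$ on $K_\beta$. Then $\int u\bar\nu_\beta\,dA=\ell_\beta c_\beta(u)$ for harmonic $u$, so $\nu_\beta$ represents $\nabla\ell_\beta$. With the coefficients from \eqref{e:frame}, the differential $\mu_\alpha=\sum_\beta x_{\alpha\beta}\nu_\beta$ represents $u_\alpha$, and $|\mu_\alpha|\prec1$. Form the family $X_z$, $|z|\leq r$, as in Lemma \ref{l:analytic}.

The map $X\to X_z$ is $3$-quasiconformal, so lengths change by a factor of at most $3$. The preceding results therefore apply to $(X_z,\PP)$, and by Lemma \ref{l:chain}(2) the weights of $X_z$ are comparable to those of $X$. The lifted map carries each lift of $K_\beta$ into a bounded neighborhood of the corresponding lift of the geodesic $\beta$. At $X_z$, the field $\partial/\partial z^\alpha$ is represented by a Beltrami differential whose modulus is at most $\frac43|\mu_\alpha|$, transported by this map. The kernel bound for harmonic projection and \eqref{e:series} show that its harmonic representative is
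\[\prec\sum_\beta\frac{w_{\alpha\beta}}{\ell_\beta}P_\beta\prec P_\alpha.\]
So $\partial/\partial z^\alpha$ has type $\alpha$ at every point of the chart.

By Lemma \ref{l:hess} and \eqref{e:U}, throughout the chart we have
\begin{equation}\label{e:c0}
g_{i\bar j}\prec w_{ij},\qquad U_{i\bar j}\prec\ell_ew_{ij},\qquad\ell_eU_i\prec w_{ie},
\end{equation}
where the weights and $\ell_e$ are evaluated at $X$. In case (3) we also get $f_{i\bar j}\prec w_{ij}$. Indeed, $f$ is then a function of $U$ with bounded derivatives, and $U_iU_{\bar j}\prec w_{ie}w_{je}\prec w_{ij}$.

All of these functions have uniformly bounded derivatives of every order on $|z|\leq r/2$, by Lemma \ref{l:analytic}. The interpolation inequality
\[\|\psi\|_{C^2}\leq C_m\|\psi\|_{C^0}^{1-2/m}\|\psi\|_{C^m}^{2/m}\]
now shows that their first and second derivatives obey the same bounds, with $\wk$ in place of $\prec$. This proves (1)--(3) in the coordinates $z$.

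It remains to arrange that $\partial_kg_{i\bar j}=0$. Let $\Gamma^p_{ik}=\sum_qg^{p\bar q}\partial_kg_{i\bar q}$ at $X$, and define new coordinates $\zeta$ by $z^p=\zeta^p-\frac12\sum\Gamma^p_{ik}\zeta^i\zeta^k$. For any function $\psi$, the derivative $\psi_{i\bar j}$ at $X$ is unchanged. The derivatives $\psi_{ik\bar j}$ and $\psi_{i\bar jk\bar l}$ are replaced by
\[\psi_{ik\bar j}-\Gamma^p_{ik}\psi_{p\bar j}\qquad\text{and}\qquad\psi_{i\bar jk\bar l}-\Gamma^p_{ik}\psi_{p\bar j\bar l}-\overline{\Gamma^q_{jl}}\psi_{ik\bar q}+\Gamma^p_{ik}\overline{\Gamma^q_{jl}}\psi_{p\bar q},\]
with summation over $p$ and $q$. We have $\partial_kg_{i\bar q}\wk w_{iq}$ and $g^{p\bar q}=w_{pq}/(\ell_p\ell_q)$. So the contraction rule shows that each new term satisfies the bound claimed for the old one.
\end{proof}

The derivatives in the proposition are symmetric in their holomorphic indices and in their antiholomorphic indices, and $U$ is real. So (1) and (3) hold for any choice of one holomorphic and one antiholomorphic index, and (2) holds for any single index. Multiplying (1) by (2), and using $w_{\gamma e}\prec\ell_e$ to absorb a small negative power of $\ell_e$, we obtain
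\begin{equation}\label{e:mixed}
|U_{i\bar j}|^2\wk w_{ij}w_{je},\qquad|U_{ik\bar j}|^2\wk w_{ij}w_{ke}.
\end{equation}

\section{McMullen's metric is negatively curved}

This section proves Theorem \ref{t:2}. We first expand the potential $F$ to fourth order. We then identify the terms which can be neglected, and finally compare the remaining ones. Throughout, we work at a point $X$ in the coordinates of Proposition \ref{p:coord}. Note that $a^e_i=-\frac12$ if $i=e$, and $a^e_i=0$ otherwise.

\subsection{Expansion of the potential}

Call a tensor $\rho$ \emph{negligible} if $|\rho_{i\bar jk\bar l}|^2\wk w_{ij}w_{kl}$. For $e\in\EE$, define
\[M^e=3\,\sigma^e\otimes\sigma^e+2\,\sigma^e\odot\tau^e+2\,\tau^e\odot\sigma^e+\tau^e\odot\tau^e,\]
where $(\sigma\otimes\sigma)_{i\bar jk\bar l}=a_ia_k\bar a_j\bar a_l$.

\begin{proposition}\label{p:expand}
At $X$ we have
\[F_{i\bar j}=\sum_{e\in\EE}\sigma^e_{i\bar j}+\eta_{i\bar j},\qquad F_{ik\bar q}=\sum_{e\in\EE}a^e_ia^e_k\bar a^e_q+r_{ik\bar q},\qquad F_{i\bar jk\bar l}=\sum_{e\in\EE}M^e_{i\bar jk\bar l}+\rho_{i\bar jk\bar l},\]
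where $\eta_{i\bar j}\prec w_{ij}$, $|r_{ik\bar q}|^2\wk w_{iq}w_{kq}$, and $\rho$ is negligible.
\end{proposition}

\begin{proof}
Curves of length greater than $\ell_0$ contribute nothing near $X$. Curves with length in $[\ell_0/2,\ell_0]$ contribute only to $\eta$, $r$ and $\rho$, by Proposition \ref{p:coord}(3). For $e\in\EE$, the function $f=\varphi(\ell_e)$ equals $-\log U$ plus a constant near $X$.

By \eqref{e:U}, at $X$ we have $U=1$, $U_i=a_i$, $U_{i\bar j}=-\tau_{i\bar j}$ and $U_{ik}=3a_ia_k+y_{ik}$. The vectors $u_i$ have type $i$, so Lemma \ref{l:hess} applies to them. The first formula follows from $f_{i\bar j}=\sigma_{i\bar j}+\tau_{i\bar j}$. Next,
\[f_{ik\bar q}=-2a_ia_k\bar a_q+U_{ik}\bar a_q+U_{i\bar q}a_k+U_{k\bar q}a_i-U_{ik\bar q}.\]
The first two terms add up to $a_ia_k\bar a_q+y_{ik}\bar a_q$. The term $y_{ik}\bar a_q$ vanishes unless $q=e$, and then it is $O(w_{iq}w_{kq})$. The term $U_{i\bar q}a_k$ vanishes unless $k=e$, and then \eqref{e:mixed} gives the bound required of $r$. The term $U_{k\bar q}a_i$ is symmetric to it. The last term is covered by Proposition \ref{p:coord}(1), applied to both pairs $(i,q)$ and $(k,q)$.

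Finally,
\begin{align*}
f_{i\bar jk\bar l}={}&6a_ia_k\bar a_j\bar a_l-2\big(U_{ik}\bar a_j\bar a_l+\overline{U_{jl}}\,a_ia_k\big)+U_{ik}\overline{U_{jl}}\\
&+\big(2\,\sigma\odot\tau+2\,\tau\odot\sigma+\tau\odot\tau\big)_{i\bar jk\bar l}\\
&+U_{ik\bar j}\bar a_l+U_{ik\bar l}\bar a_j+U_{i\bar j\bar l}\,a_k+U_{k\bar j\bar l}\,a_i-U_{i\bar jk\bar l}.
\end{align*}
The first line is $(6-12+9)a_ia_k\bar a_j\bar a_l$ plus terms containing $y$. Since $a_i\prec w_{ie}/\ell_e$ and $y_{ik}\prec w_{ie}w_{ke}$, each of these terms is $O(w_{ie}w_{je}w_{ke}w_{le}/\ell_e^2)=O(w_{ij}w_{kl})$, and so is negligible. In the third line, $U_{ik\bar j}\bar a_l$ vanishes unless $l=e$, and is then negligible by \eqref{e:mixed}. The next three terms are handled in the same way. The last is negligible by Proposition \ref{p:coord}(1), applied to $(i,j)$ and to $(k,l)$.
\end{proof}

\subsection{Absorbing the errors}

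The negativity of the curvature of $h$ will be measured by larger weights than that of $g$. Put
\[\widetilde w_{\alpha\beta}=w_{\alpha\beta}+\eps\sum_{e\in\EE}\frac{w_{\alpha e}w_{e\beta}}{\ell_e^2},\qquad[A]^2=\sum_{\alpha,\beta}\widetilde w_{\alpha\beta}|A^{\alpha\bar\beta}|^2.\]
The added term pays for the loss in the exponent.

\begin{lemma}[Absorption]\label{l:absorb}
If $\rho$ is negligible and $\eps\leq1$, then $\eps\,\rho(A)\prec\eps^{1/2}[A]^2$.
\end{lemma}

\begin{proof}
Take $\kappa=1/(6\xi)$. By the Cauchy--Schwarz inequality, $\rho(A)\prec\sum w_{\alpha\beta}^{1-\kappa}|A^{\alpha\bar\beta}|^2$. So it suffices to show that $\eps w_{\alpha\beta}^{1-\kappa}\prec\eps^{1/2}\widetilde w_{\alpha\beta}$.

Let $e$ be the shortest curve in a chain attaining the maximum in Lemma \ref{l:chain}(2), with $e=\alpha$ if $\alpha=\beta$. Then $w_{\alpha\beta}\succ\ell_e^{3\xi}$, so $w_{\alpha\beta}^{-\kappa}\prec\ell_e^{-1/2}$. If $e\notin\EE$, this quantity is bounded and we are done. If $e\in\EE$, cutting the chain at $e$ gives $w_{\alpha e}w_{e\beta}\succ\ell_ew_{\alpha\beta}$. Hence
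\[\widetilde w_{\alpha\beta}\succ w_{\alpha\beta}(1+\eps/\ell_e)\geq w_{\alpha\beta}(\eps/\ell_e)^{1/2}\succ\eps^{1/2}w_{\alpha\beta}^{1-\kappa}.\qedhere\]
\end{proof}

\subsection{Proof of the main theorem}

\begin{theorem}\label{t:main}
If $\eps$ is small in terms of $S$ and $\varphi$, then $h$ is positive definite and $\Theta^h(A)\succ[A]^2$ for all $A$.
\end{theorem}

\begin{proof}
By Proposition \ref{p:expand}, $h=h_0+\eps\eta$ with $h_0$ as in Lemma \ref{l:couple}. Since $\eta_{i\bar j}\prec\sqrt{\ell_i\ell_j}$, Theorem \ref{t:frame} shows that $-\frac12g\leq\eps\eta\leq\frac12g$ for small $\eps$. Put $m_\alpha=\ell_\alpha+\eps$ for $\alpha\in\EE$, and $m_\alpha=\ell_\alpha$ otherwise. Then
\begin{equation}\label{e:hsize}
h\asymp h_0\asymp\sum_\alpha m_\alpha|c_\alpha|^2.
\end{equation}
Lemma \ref{l:inv} applies to both $h$ and $h_0$. It shows that both inverses satisfy
\begin{equation}\label{e:hinv}
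h^{p\bar q}\prec\frac{w_{pq}}{\ell_p\ell_q},\qquad\eps\,h^{p\bar e}\prec\frac{w_{pe}}{\ell_p}\quad(e\in\EE).
\end{equation}
As $\partial_kg_{i\bar j}=0$ at $X$, formula \eqref{e:theta} reads
\begin{equation}\label{e:master}
\Theta^h_{i\bar jk\bar l}=\Theta^g_{i\bar jk\bar l}+\eps F_{i\bar jk\bar l}-\eps^2\sum_{p,q}h^{p\bar q}F_{ik\bar q}\overline{F_{jl\bar p}}.
\end{equation}
We expand the last sum using Proposition \ref{p:expand}.

\smallskip
\emph{Step 1: terms containing $r$.} By \eqref{e:hinv} and the contraction rule,
\[|h^{p\bar q}r_{ik\bar q}\overline{r_{jl\bar p}}|^2\wk w_{ij}w_{kl},\]
where we contract along $i,q,p,j$ and along $k,q,p,l$. A term $\eps h^{p\bar q}a^e_ia^e_k\bar a^e_q\overline{r_{jl\bar p}}$ vanishes unless $i=k=q=e$. In that case the second bound in \eqref{e:hinv}, with contraction along $e,p,j$ and $e,p,l$, shows that its squared modulus is $\wk w_{ej}w_{el}$. The conjugate terms are treated likewise. So every term of \eqref{e:master} containing $r$ is $\eps$ times a negligible tensor.

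\smallskip
\emph{Step 2: the remaining quadratic terms.} Evaluated on $A$, these are
\begin{equation}\label{e:quad}
-\frac{\eps^2}{64}\sum_{e,e'\in\EE}h^{e'\bar e}A^{e\bar e'}\overline{A^{e'\bar e}}.
\end{equation}
Since $h\geq\frac\eps4|c_e|^2$, we have $h^{e\bar e}\leq4/\eps$. So the term with $e'=e$ is at least $-\frac\eps{16}|A^{e\bar e}|^2=-\eps|\sigma^e(A)|^2$.

For $e\neq e'$ we use the identity $h^{-1}=h_0^{-1}-\eps h_0^{-1}\eta h^{-1}$. Together with \eqref{e:hinv} and Lemma \ref{l:chain}(1), it gives
\[\eps^2|h^{e'\bar e}-h_0^{e'\bar e}|\prec\eps\sum_{p,q}\frac{w_{e'p}}{\ell_p}\,w_{pq}\,\frac{w_{qe}}{\ell_q}\prec\eps\,w_{ee'}.\]
By Lemmas \ref{l:couple} and \ref{l:lower}, the off-diagonal part of \eqref{e:quad} is therefore at least
\[-\frac{40}{64}\sum_{e\neq e'}w_{ee'}|A^{e\bar e'}|^2-O(\eps)[A]^2\ \geq\ -\frac12\GG(A)-O(\eps)[A]^2.\]

\smallskip
\emph{Step 3: the contribution of one short curve.} Fix $e\in\EE$ and drop it from the notation. Since $\sigma$ has rank one, $|\sigma(A)|^2=\|A\|^2_{\sigma,\sigma}$. Using $\tau\geq0$, we find
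\begin{align*}
M(A)-|\sigma(A)|^2&=2|\sigma(A)|^2+4\re\big(\sigma(A)\overline{\tau(A)}\big)+|\tau(A)|^2+2\|A\|^2_{\sigma,\tau}+2\|A\|^2_{\tau,\sigma}+\|A\|^2_{\tau,\tau}\\
&\geq\|A\|^2_{\sigma+\tau,\sigma+\tau}-3|\tau(A)|^2.
\end{align*}
By Lemma \ref{l:hess},
\[|\tau(A)|^2\prec[A]^2\qquad\text{and}\qquad\|A\|^2_{\sigma+\tau,\sigma+\tau}\succ\sum_{\alpha,\beta}\frac{w_{\alpha e}w_{e\beta}}{\ell_e^2}|A^{\alpha\bar\beta}|^2.\]

\smallskip
\emph{Step 4: conclusion.} Insert Theorem \ref{t:tw} and Steps 1--3 into \eqref{e:master}, and apply Lemma \ref{l:absorb} to the negligible terms. We obtain
\[\Theta^h(A)\geq\tfrac12\GG(A)+\eps\sum_{e\in\EE}\|A\|^2_{\sigma^e+\tau^e,\sigma^e+\tau^e}-O(\eps^{1/2})[A]^2.\]
By Lemma \ref{l:lower} and Step 3, the sum of the first two terms is $\succ[A]^2$, with a constant independent of $\eps$ and $X$. This proves the theorem for small $\eps$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:2}]
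The metric $h$ is K\"ahler and invariant by construction. Its curvature is very strongly negative by Theorem \ref{t:main}.

The other properties are due to McMullen \cite{McM00}, and we check that they hold for our parameters. With $\eps$ fixed, \eqref{e:hsize} shows that $h$ is comparable to $\sum|c_\alpha|^2$. The Teichm\"uller norm $\|u\|_T$ is at most $\sup|u|$, which is $\prec\sum|c_\alpha(u)|$ because $|u_\alpha|\prec P_\alpha\prec1$. Conversely, $|d\log\ell_\alpha(u)|\leq2\|u\|_T$, and applying this to $u$ and $iu$ gives $|c_\alpha(u)|\prec\|u\|_T$. So $h$ is comparable to the Teichm\"uller norm. Completeness follows, as does finiteness of the volume by \cite{McM00}.

In the chart $z$ from the proof of Proposition \ref{p:coord}, the coefficients of $h$ have bounded derivatives by Lemma \ref{l:analytic}, and $h^{-1}$ is bounded at the origin. So the curvature is bounded.
\end{proof}

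\begin{remark}[Rate of flattening]
Lemma \ref{l:chain}(2) and Theorem \ref{t:main} show that all sectional curvatures of $h$ at $X$ are at most $-c\cdot\mathrm{sys}(X)^{3\xi}$, where $\mathrm{sys}(X)$ is the systole and $c>0$ does not depend on $X$.
\end{remark}

\section{Fixed sets and barycenters}\label{s:app}

Now let $S$ be any surface of finite type with $\dim\TT(S)>0$. We first obtain the punctured case of Theorem \ref{t:1} by realizing $\TT(S)$ as a fixed set.

\begin{proof}[Proof of Theorem \ref{t:1}]
The closed torus has the same Teichm\"uller space as the punctured torus. By Theorem \ref{t:2}, we may therefore assume that $S$ has punctures.

Since $\pi_1(S)$ is finitely generated and residually finite, it has a characteristic subgroup of finite index such that every peripheral loop has order at least $7$ in the quotient $H$. Filling in the punctures of the corresponding cover gives a closed surface $\widehat S$ on which $H$ acts. The orbifold $\widehat S/H$ has negative Euler characteristic, so $\widehat S$ has genus at least two.

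Lifting complex structures identifies $\TT(S)$ with $\Fix(H)\subset\TT(\widehat S)$. This identification is biholomorphic and is an isometry of Teichm\"uller metrics; see \cite{RS09} and \cite[Section 4.1]{Dur14}. Because the cover is characteristic, every mapping class of $S$ lifts to a mapping class of $\widehat S$ which normalizes $H$.

Restrict the metric of Theorem \ref{t:2} to $\Fix(H)$. The result is K\"ahler, invariant under $\MCG(S)$, and comparable to the Teichm\"uller norm. It is therefore complete, and it has finite covolume by \cite{McM00}. The fixed set of a group of isometries is totally geodesic, so its curvature tensor is the restriction of the ambient one. This gives (2) and (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:3}]
By Theorem \ref{t:1}, $(\TT(S),h)$ is a Hadamard manifold. Its barycenter map is defined on probability measures with finite first moment, commutes with isometries, and is $1$-Lipschitz for the $1$-Wasserstein distance \cite[Theorem 6.3]{Stu03}. Since $d_h$ and $d_T$ are bi-Lipschitz equivalent, (1) follows.

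For (2), let $\pi_H(X)$ be the barycenter of the average of the Dirac masses at the points $f\cdot X$, $f\in H$. This point is fixed by $H$, and it equals $X$ if $X\in\Fix(H)$. The measures associated to $X$ and $Y$ are at Wasserstein distance at most $d_T(X,Y)$. The measure associated to $X$ is within $\diam_T(H\cdot X)$ of the Dirac mass at $X$. Now apply (1).

For (3), the set $\Fix(H)$ is $h$-convex, and hence so are its closed $h$-neighborhoods. By (2), a neighborhood of radius comparable to $R$ contains $\Fix^T_R(H)$. Since $\diam_T(H\cdot X)\leq2d_T(X,\Fix(H))$, this neighborhood lies in $\Fix^T_{CR}(H)$ once $C$ is enlarged.
\end{proof}

\begin{remark}[Nonquasiconvexity]
Part (3) is compatible with Durham's examples in which $\Fix^T_R(H)$ is not quasiconvex. Those examples concern Teichm\"uller geodesics. The geodesics of $h$ are uniform bi-Lipschitz paths for $d_T$, and one which joins two points of $\Fix^T_R(H)$ stays in $\Fix^T_{CR}(H)$.
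\end{remark}

\end{document}
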